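\documentclass{article}
\usepackage{amsmath,amssymb}
\makeatletter\@addtoreset{equation}{section}\makeatother
\renewcommand{\theequation}{\thesection-\arabic{equation}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\def\R{\mathbb R}\def\C{\mathbb C}\def\E{\mathbb E}\def\P{\mathbb P}
\def\M{\mathbb M}\def\d{{\rm d}}\def\supp{\operatorname{supp}}
\def\Proof{\noindent{\bf Proof.} }\def\QED{{\bf Q.E.D.}\par\medskip}

\begin{document}
\begin{center}
{\Large\bf The Cauchy matrix chain at the origin:\\ spectral curve and universality}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study chains of $p$ positive Hermitean matrices of size $N$ with Cauchy interaction, when nothing keeps the eigenvalues away from the origin. The spectral curve theorem of Bertola, Gekhtman and Szmigielski is extended to this setting, and the singularity of the curve at the origin yields a number $\kappa\ge0$. For every $p$ we prove that, on the scale $N^{-p-1}$, the correlation kernels converge to those of the Meijer-G field if $\kappa>0$, and that there are no eigenvalues if $\kappa=0$. This settles the universality conjecture of Bertola and Bothner, previously proved for $p=2,3$ and linear potentials. The potentials need only be continuous, and Lipschitz near the origin. The proof uses the FKG inequality in place of a steepest descent analysis.
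\end{abstract}

\tableofcontents

\section{Introduction}

The local statistics of a matrix model are usually found in two stages. A potential problem produces a spectral curve, and the curve then guides the steepest descent analysis of a Riemann--Hilbert problem. Bertola, Gekhtman and Szmigielski \cite{BGS} set out this programme for the Cauchy two-matrix model. That model is the case $p=2$ of the measure
\begin{equation}\label{matrix}
\frac{\prod_{j=1}^p\det(M_j)^{a_j}\,e^{-N{\rm Tr}\,V_j(M_j)}\,\d M_j}{\prod_{j=1}^{p-1}\det(M_j+M_{j+1})^N}
\end{equation}
on $p$-tuples of positive $N\times N$ matrices. What is known depends on the behaviour of the potentials at the origin, where the interaction is singular.
\begin{itemize}
\item Suppose they are analytic on $(0,\infty)$ and diverge at the origin. Then for $p=2$ the shifted resolvents solve a cubic equation \cite[Thm.~5.1]{BGS}. Balogh and Bertola \cite{BaBe} supplied the regularity assumed there and treated all $p$. The steepest descent analysis for $p=2$ is in \cite{BGS2}.
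\item If they are finite at the origin, the potential problem is still well posed \cite{HK}, but the supports may meet at the singularity. For $V_j(x)=x$ a new limit appears there, the {\bf Meijer-G field}. This was proved for $p=2$ in \cite{BGS3} and for $p=3$ by Bertola and Bothner \cite{BB}, who also outlined the cases $p=4,5,6$. They conjectured the same limit for every $p$ and real-analytic potentials \cite[Conj.~2.10]{BB}.
\end{itemize}
To our knowledge the conjecture was open for general potentials even when $p=2$, and for general $p$ even when $V_j(x)=x$. Related limits for the one-level Muttalib--Borodin ensembles were obtained by steepest descent in \cite{KM,Mo,WZ}.

Our results hold for every $p\ge1$.
\begin{enumerate}
\item The spectral curve exists, and the supports are finite unions of intervals, without any repulsion from the origin (Thm.~\ref{curve}).
\item For potentials that are Lipschitz near $0$, a single number $\kappa\ge0$ governs all the equilibrium measures there. It is positive whenever each $V_j$ attains its minimum at $0$ (Thm.~\ref{origin}). In the analytic case it is read off from the curve; for the cubic $y^3-Ry-D=0$ of \cite{BGS} one has $\kappa^3=\lim_{z\to0}z^2D(z)$.
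\item If $\kappa>0$, all $p^2$ kernels converge to the Meijer-G kernels on the scale $(\kappa N)^{-p-1}$. If $\kappa=0$, there are no eigenvalues on the scale $N^{-p-1}$. So {\bf the conjectured limit holds if and only if $\kappa>0$} (Thm.~\ref{main}). Neither analyticity nor any condition on the shape of the supports is needed.
\end{enumerate}

The method rests on two features of the Cauchy interaction: total positivity and scale invariance. We freeze all but the lowest $\delta N$ eigenvalues of each matrix. The others depend monotonically on the frozen ones, and a slight dilation of the frozen eigenvalues outweighs any change of potential. The model is thus squeezed between two dilates of a solvable chain. Conditioning on outer particles is taken from Bourgade, Erd\H os and Yau \cite{BEY}, and universality by comparison with a classical weight goes back to Lubinsky \cite{Lu}. The positive association of ordered log-gases is known; see \cite{KR,BKM}.

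Sect.~\ref{schain} collects the finite-$N$ identities and the limiting kernels. Sect.~\ref{slarge} treats the potential problem and the spectral curve. The comparison principle is proved in Sect.~\ref{scomp}, the solvable chain is analysed in Sect.~\ref{ssolv}, and Sect.~\ref{suniv} combines them. App.~\ref{app} contains the large deviation estimate.

\begin{remark}\rm
When $\kappa=0$ we do not identify the limits that may appear on scales larger than $N^{-p-1}$. We also do not claim that the Lipschitz condition is the weakest possible.
\end{remark}

\section{The Cauchy chain}\label{schain}

Throughout we use the notation
\[
\alpha=\frac1{p+1},\quad s_j=\sin\pi j\alpha,\quad \epsilon_j=(-1)^{j-1},\quad a_{k\ell}=a_k+\dots+a_\ell,\quad b_j=a_{1j},\quad b_0=0.
\]
The integer $N$ is large, and $c,C$ are positive constants independent of $N$.

We shall need levels of unequal sizes $t_jN$, with fixed positive integers $t_j$. Levels $0$ and $p+1$ are empty. A configuration $X$ consists of ordered tuples $X_j=(0<x_{j1}<x_{j2}<\dots)$, and its density is $\varrho/\mathcal Z$, where
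\begin{equation}\label{density}
\varrho(X)=\Xi(X)\prod_{j,k}w_j(x_{jk}),\qquad
\Xi(X)=\frac{\prod_j\Delta(X_j)^2}{\prod_{j<p}\prod_{k,l}(x_{jk}+x_{j+1,l})},
\end{equation}
and $w_j(x)=x^{a_j}e^{-NV_j(x)}$. When all $t_j=1$, this is the eigenvalue density of (\ref{matrix}) \cite{BGS}.

\begin{assumption}\label{ass}
We have $a_{k\ell}>-1$ for all $k\le\ell$. Each $V_j:[0,\infty)\to(-\infty,+\infty]$ is continuous and is finite on $(0,\infty)$, and
\[
\liminf_{x\to\infty}\frac{V_j(x)}{\ln x}>\beta_j:=2t_j-t_{j-1}-t_{j+1}.
\]
\end{assumption}
This assumption is always in force. We call the chain {\bf Lipschitz} if, in addition, every $V_j$ is Lipschitz in some neighbourhood of $0$. We then normalize $V_j(0)=0$.

\subsection{Correlation kernels}

Let all $t_j=1$. Put $\mathbf e(x)=(1,x,\dots,x^{N-1})^t$ and
\[
(T_jh)(y)=\int_0^\infty\frac{h(x)w_j(x)}{x+y}\,\d x,\qquad
\psi_\ell=T_{\ell-1}\cdots T_1\mathbf e,\qquad \phi_j=T_{j+1}\cdots T_p\mathbf e .
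\]
The bimoment matrix $I=\int\psi_j\phi_j^tw_j$ does not depend on $j$. The formul\ae\ of Andr\'eief and Cauchy give $\det I=\mathcal Z>0$. For $1\le j,\ell\le p$ let
\begin{equation}\label{kernel}
\M_{j\ell}(x,y)=\phi_j(x)^tI^{-1}\psi_\ell(y)-\mathbf 1_{j<\ell}\Big(T_{\ell-1}\cdots T_{j+1}\frac1{x+\cdot}\Big)(y).
\end{equation}
The eigenvalues form a determinantal field with kernels $\mathbb K_{j\ell}(x,y)=\sqrt{w_j(x)w_\ell(y)}\,\M_{j\ell}(x,y)$ \cite{EM,BB}. We have
\begin{equation}\label{down}
\M_{j-1,1}(\cdot,y)=T_j\M_{j1}(\cdot,y),\qquad 1\le j\le p,
\end{equation}
where the case $j=1$ defines $\M_{01}$. Write $P_j(z)=\prod_k(x_{jk}+z)$.

The next identities are of a standard kind. The third is the part of the Christoffel--Darboux formula \cite[Thm.~2.8]{BB} that we need.

\begin{lemma}\label{finite}
\begin{enumerate}
\item[(i)] For $1\le j\le p$, integrating over configurations $X'$ with $N-1$ points on levels $1,\dots,j$ and $N$ points on the others,
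\[
\M_{j1}(x,y)=\frac1{\mathcal Z}\int\frac{P_1(-y)P_j(-x)}{P_{j+1}(x)}\,\varrho(X')\,\d X' .
\]
\item[(ii)] $\E\,[P_1(-y)/P_1(x)]=1-(x+y)\M_{01}(x,y)$.
\item[(iii)] The kernel $(\epsilon_jx-\epsilon_\ell y)\M_{j\ell}(x,y)$, with rows indexed by $(j,x)$ and columns by $(\ell,y)$, $1\le j,\ell\le p$, has rank at most $p+1$.
\end{enumerate}
\end{lemma}

\Proof Andr\'eief's formula for the cofactors of $I$ gives
\begin{equation}\label{cof}
\mathcal Z\,\M_{j1}(x,y)=\int\det[\mathbf e(y),\psi_j(X_j')]\,\det[\phi_j(x),\phi_j(X_j')]\prod_k w_j(x'_{jk})\,\d X_j' .
\end{equation}
Expanding both determinants by Andr\'eief's formula and evaluating the Cauchy determinants yields (i).

For (ii), let $L_k$ be the Lagrange basis polynomials with nodes $X_1$. Then
\[
\frac{P_1(-y)}{P_1(x)}=1-(x+y)\sum_k\frac{L_k(y)}{x+x_{1k}} .
\]
The density of $X_1$ is $\det\mathbf e(X_1)\det\phi_1(X_1)\prod w_1/\mathcal Z$. Multiplication by $L_k(y)$ replaces $x_{1k}$ by $y$ in the first determinant. Now use (\ref{cof}) with $j=1$.

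For (iii), consider the tuples $(h_1,\dots,h_p)$ such that $h_1$ is a polynomial of degree $\le N$, each $h_{\ell+1}-T_\ell h_\ell$ is constant, and $\int y^mh_pw_p=0$ for $m\le N-2$. The last conditions are independent because $I$ is invertible, so these tuples form a space of dimension $p+1$. For fixed $(j,x)$ the functions $m_\ell=\M_{j\ell}(x,\cdot)$ satisfy
\[
m_{\ell+1}(y)=T_\ell m_\ell(y)-\frac{\delta_{j\ell}}{x+y},\qquad \int \mathbf e\,m_pw_p=\delta_{jp}\,\mathbf e(x).
\]
Since $T_\ell(yh)+yT_\ell h$ is constant, the tuple $h_\ell=(\epsilon_jx-\epsilon_\ell y)m_\ell$ lies in that space. \QED

\subsection{The Meijer-G kernels}

For $1\le\ell\le p$ and $0\le j\le p$ let
\[
f_\ell(\eta)=\int\frac{\prod_{s<\ell}\Gamma(u-b_s)}{\prod_{s\ge\ell}\Gamma(1+b_s-u)}\,\frac{\eta^{-u}\,\d u}{2\pi i},\qquad
g_j(\xi)=\int\frac{\prod_{s\ge j}\Gamma(b_s-v)}{\prod_{s<j}\Gamma(1-b_s+v)}\,\frac{\xi^{v}\,\d v}{2\pi i}.
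\]
Here $0\le s\le p$. The contours are loops around all the poles, run upwards, with ends at $-\infty$ for $u$ and at $+\infty$ for $v$. Put $K(u)=(-1)^p\prod_{s=0}^p(u-b_s)$ and $\vartheta_\xi=\xi\partial_\xi$. The kernels of \cite[Def.~2.9]{BB} are
\begin{equation}\label{G}
\mathcal G_{j\ell}(\xi,\eta)=\frac{B_{j\ell}(\xi,\eta)}{\epsilon_j\xi-\epsilon_\ell\eta},\qquad
B_{j\ell}=\frac{K(u)-K(v)}{u-v}\bigg|_{u=-\vartheta_\eta,\ v=\vartheta_\xi}g_j(\xi)f_\ell(\eta).
\end{equation}

\begin{lemma}\label{meijer}
\begin{enumerate}
\item[(i)] For $r>0$, the value of $\xi^{-b_{j-1}}g_{j-1}(\xi)$ at $re^{-i\pi}$ minus its value at $re^{i\pi}$ is $2\pi i\,r^{-b_{j-1}}g_j(r)$.
\item[(ii)] If $1\le\ell\le j$, then $\mathcal G_{j\ell}(\xi,\eta)=\int_0^1g_j(t\xi)f_\ell(t\eta)\,\d t$.
\item[(iii)] The kernel $(B_{j\ell})$ has rank $p+1$, and so does its block $B_{p1}$.
\end{enumerate}
\end{lemma}

\Proof Part (i) is the reflection formula for $\Gamma(b_{j-1}-v)$.

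Shifting the integration variables gives $K(-\vartheta)f_\ell=\epsilon_\ell\eta f_\ell$ and $K(\vartheta)g_j=\epsilon_j\xi g_j$. Hence
\[
\partial_tB_{j\ell}(t\xi,t\eta)=(\epsilon_j\xi-\epsilon_\ell\eta)\,g_j(t\xi)f_\ell(t\eta).
\]
Suppose no $a_{k\ell}$ is an integer. By residues, $B_{j\ell}(t\xi,t\eta)$ is a series in the powers $t^{b_s-b_r+m}$ with $r<\ell\le j\le s$ and $m\ge0$. The terms with $m=0$ vanish because $K(b_r)=K(b_s)=0$, and the others have positive exponents. This proves (ii) for generic $a_j$, and by continuity for all.

Finally, the coefficients of $(K(u)-K(v))/(u-v)$ form an invertible anti-triangular matrix of size $p+1$. All Taylor coefficients of
\[
f_1(\eta)=\sum_{m\ge0}\frac{(-\eta)^m}{m!\prod_{s\ge1}\Gamma(1+b_s+m)}
\]
are nonzero, so $f_1,\vartheta f_1,\dots,\vartheta^pf_1$ are linearly independent. The same argument applies to $g_p$. This gives (iii). \QED

\section{Large $N$ behaviour}\label{slarge}

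For measures $\mu_j$ of mass $t_j$ on $[0,\infty)$ let
\[
S[\mu]=\sum_j\iint\ln\frac1{|x-y|}\,\d\mu_j\d\mu_j+\sum_{j<p}\iint\ln(x+y)\,\d\mu_j\d\mu_{j+1}+\sum_j\int V_j\,\d\mu_j ,
\]
with $S=+\infty$ unless all the integrals converge absolutely. Write $\mathcal U_j(z)=-\int\ln|z-y|\,\d\mu_j(y)$ and $\mu_j^N=\frac1N\sum_k\delta_{x_{jk}}$. The following is proved in App.~\ref{app}.

\begin{proposition}\label{lln}
$S$ has a unique minimizer $\mu$. It has compact support and no atoms. For suitable constants $\gamma_j$, the function
\begin{equation}\label{EL}
V_j(x)+2\mathcal U_j(x)-\mathcal U_{j-1}(-x)-\mathcal U_{j+1}(-x)-\gamma_j
\end{equation}
is $\ge0$ almost everywhere on $(0,\infty)$ and $\le0$ on $\supp\mu_j\setminus\{0\}$. For each $\varepsilon>0$ there is $c>0$ such that, for large $N$,
\[
\P\Big(\sup_{j,x}\big|\mu_j^N[0,x]-\mu_j[0,x]\big|>\varepsilon\Big)\le e^{-cN^2}.
\]
\end{proposition}

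\subsection{The equilibrium measures at the origin}

From now on $\mu$ is the minimizer. Set
\[
u_j(z)=\int\ln|1-z/y|\,\d\mu_j(y),\qquad F_j(x)=2u_j(x)-u_{j-1}(-x)-u_{j+1}(-x).
\]

\begin{theorem}\label{origin}
For a Lipschitz chain, $\int|\ln y|\,\d\mu_j<\infty$. The integrals in
\begin{equation}\label{kappa}
\kappa:=\frac{\alpha^2}{\pi}\sum_{j=1}^ps_j\int_0^\infty F_j(x)\,x^{-1-\alpha}\,\d x
\end{equation}
converge absolutely, and $\kappa\ge0$. As $x\downarrow0$,
\begin{equation}\label{asym}
x^{-\alpha}\mu_j[0,x]\to\frac{\kappa s_j}{\pi\alpha},\qquad
x^{1-\alpha}\int\frac{\d\mu_j(y)}{x+y}\to\frac{\kappa s_j}{s_1}.
\end{equation}
If $t_j=1$ and $V_j\ge V_j(0)$ for every $j$, then $\kappa>0$.
\end{theorem}

\Proof We use the principle of domination \cite[Thm.~II.3.2]{ST}. It concerns compactly supported positive measures $\nu,\nu'$, where $\nu$ has finite energy and at least the mass of $\nu'$. If their potentials satisfy $\mathcal U^\nu\le\mathcal U^{\nu'}+{\rm const}$ $\nu$-a.e., then the same inequality holds everywhere.

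Let $A$ be the adjacency matrix of the chain. Its eigenvalues are $2\cos\pi m\alpha$, $1\le m\le p$, and the largest has the unit eigenvector $\sqrt{2\alpha}\,(s_j)$.

{\em Step 1: the potentials are finite at $0$.} The rotational average of $\mu_j$ has potential $\mathcal U_j^\circ(z)=-\int\ln\max(|z|,y)\,\d\mu_j$. It differs from $\mathcal U_j(-|z|)$ by a bounded amount. By (\ref{EL}),
\[
2\mathcal U_j\le\mathcal U^\circ_{j-1}+\mathcal U^\circ_{j+1}+C\qquad\mu_j\text{-a.e.}
\]
Add to $2\mu_j$ a large uniform mass on a circle surrounding all the supports. Its potential is constant inside, and all the potentials are bounded on the circle. Domination therefore extends the inequality, with another $C$, to the whole disc. Evaluate at $-x$, multiply by $s_j$ and sum:
\[
(2-2\cos\pi\alpha)\sum_js_j\,\mathcal U_j(-x)\le C.
\]
Letting $x\downarrow0$ gives $\int|\ln y|\,\d\mu_j<\infty$.

{\em Step 2: $F_j(x)\le Cx$ for almost all small $x$.} By (\ref{EL}) there are constants $e_j$ with
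\begin{equation}\label{EL2}
F_j\le V_j+e_j\ \text{ a.e.},\qquad F_j\ge V_j+e_j\ \text{ on }\supp\mu_j\setminus\{0\}.
\end{equation}
If $0\in\supp\mu_j$, then $e_j\le0$, because $F_j(x)\le2u_j(-x)\to0$. If $0\notin\supp\mu_j$, then $F_j(x)\le2u_j(x)\le0$ for small $x$. The claim follows in both cases. As $F_j=O(\ln x)$ at infinity, $F_j^+x^{-1-\alpha}$ is integrable.

{\em Step 3: inversion.} Use the Mellin transform $h\mapsto\int_0^\infty h(x)x^{-\zeta-1}\d x$. For $0<\Re\zeta<1$, the transform of $\ln(1+x/y)$ is $\pi y^{-\zeta}/(\zeta\sin\pi\zeta)$. That of $\ln|1-x/y|$ is $\cos\pi\zeta$ times the same expression. Define the matrix
\[
\mathsf k(x)=\frac1{2\pi i}\int_{i\R}(2\cos\pi\zeta-A)^{-1}x^\zeta\,\d\zeta=\mathsf k(1/x).
\]
Its entries are nonnegative. Indeed the Neumann series in $A$ converges on $i\R$, and $1/(2\cos\pi\zeta)$ is the transform of $\sqrt x/(2\pi(1+x))$. Moving the contour across the first pole $\zeta=\alpha$ shows that $x^{-\alpha}\mathsf k_{ij}(x)$ is bounded, and tends to $\alpha s_is_j/(\pi s_1)$ as $x\downarrow0$. We claim that
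\begin{equation}\label{poisson}
u_i(-x)=\sum_j\int_0^\infty\mathsf k_{ij}(x/r)F_j(r)\,\frac{\d r}r .
\end{equation}
Both sides are linear in $\mu$. For a point mass they are continuous and have the same Mellin transform on $0<\Re\zeta<\alpha$. The general case follows from Fubini's theorem and Step 1, since $\int\mathsf k_{ij}(x/r)\big|\ln|1\pm r/y|\big|\,\d r/r\le C(1+|\ln(x/y)|)$.

Divide (\ref{poisson}) by $x^\alpha$ and let $x\downarrow0$. The left side is nonnegative, so Step 2 and Fatou's lemma show that $F_j^-r^{-1-\alpha}$ is integrable too. Dominated convergence then gives
\[
x^{-\alpha}u_i(-x)\to\frac{\kappa s_i}{\alpha s_1},
\]
and in particular $\kappa\ge0$. Since $u_i(-x)$ is concave, this relation may be differentiated, which gives the second limit in (\ref{asym}). The first follows by Karamata's Tauberian theorem for Stieltjes transforms \cite[\S1.7]{BGT}.

{\em Step 4: positivity.} We have $\frac1r\int_0^r|F_j|\le C\sum_iu_i(-r)\to0$, so (\ref{EL2}) gives $e_j\ge0$. If $V_j\ge0$, then $F_j\ge0$ on $\supp\mu_j\setminus\{0\}$. If all $t_j=1$, domination extends this to $(0,\infty)$. Moreover $F_1\sim\beta_1\ln x$ at infinity, with $\beta_1>0$. Hence $\kappa>0$. \QED

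\begin{example}\label{ex}\rm
The value $\kappa=0$ occurs for real-analytic potentials and every $p$. Let all $t_j=1$, let $\mu_{sc}$ be the semicircle law on $[1,5]$, and take
\[
V_j(x)=\tfrac12(x-3)^2-(2-\beta_j)\int\ln(x+y)\,\d\mu_{sc}(y)+{\rm const}.
\]
Then $\mu_j=\mu_{sc}$ satisfies the variational conditions everywhere, so it is the minimizer by convexity.
\end{example}

\subsection{The spectral curve}

Let $\nu_j$ be the image of $\mu_j$ under $x\mapsto\epsilon_jx$. Put $\Sigma_j=\epsilon_j(0,\infty)$, $\mathcal V_j(z)=V_j(\epsilon_jz)$ and $W_j(z)=\int\d\nu_j(x)/(z-x)$. As in \cite{BGS,BaBe}, the shifted resolvents are
\[
Y_j=W_j-W_{j+1}+U_j\quad(0\le j\le p),\qquad U_{j-1}-U_j=\mathcal V_j',\qquad\sum_jU_j=0 .
\]

\begin{theorem}\label{curve}
Let each $V_j$ be real-analytic on $(0,\infty)$, and let all the $\mathcal V_j'$ extend meromorphically to a domain $\Omega\ni0$. Then the coefficients of
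\[
E(y,z):=\prod_{j=0}^p\big(y-Y_j(z)\big)=y^{p+1}+\sum_{k=2}^{p+1}C_k(z)\,y^{p+1-k}
\]
are meromorphic in $\Omega$, with poles only at $0$ and at the poles of the $\mathcal V_j'$. Each $\mu_j$ is absolutely continuous, and its support is a finite union of compact intervals. If the $V_j$ are analytic at $0$, then so are the functions $z^{k-1}C_k(z)$, and
\begin{equation}\label{kcurve}
\lim_{z\to0}z^pC_{p+1}(z)=(-\kappa)^{p+1}.
\end{equation}
\end{theorem}

\Proof Away from the origin we adapt the argument for one matrix; cf.\ \cite{DKM}. The function $\varphi_j=\mathcal V_j'+W_{j-1}+W_{j+1}$ is analytic near $\Sigma_j$. Varying $\nu_j$ along a smooth vector field $h$ with compact support in $\Sigma_j$ gives
\[
\iint\frac{h(x)-h(y)}{x-y}\,\d\nu_j\d\nu_j=\int h\varphi_j\,\d\nu_j .
\]
Take $h(x)=\chi(x)/(z-x)$, where the cutoff $\chi$ equals $1$ near a point $x_0\in\Sigma_j$. Up to functions of $z$ analytic near $x_0$, the two sides are $W_j^2$ and $\varphi_jW_j$. Therefore $q_j:=(\varphi_j-2W_j)^2$ is analytic across $\Sigma_j$. By Stieltjes inversion, $\nu_j$ has density $\frac1{2\pi}\sqrt{\max(-q_j,0)}$.

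Now $(Y_{j-1}-Y_j)^2=q_j$, and $Y_{j-1}+Y_j$ does not involve $W_j$. So $(y-Y_{j-1})(y-Y_j)$ continues across $\Sigma_j$. Pair the factors of $E$ in this way, with $j$ odd on the positive axis and $j$ even on the negative axis. The unpaired factors have no cut there. This proves the first assertion in $\Omega\setminus\{0\}$.

Since $\nu_j$ has no atom, $|\Im z|\,|W_j(z)|\to0$ as $z\to0$. Apply the maximum principle to
\[
C_k(z)\,(z^2-r^2/4)^k(z^2-4r^2)^k\qquad\text{on }r/2\le|z|\le2r.
\]
On the boundary the extra factor is $O(r^{3k}|\Im z|^k)$. It follows that $C_k$ grows at most like a power of $1/r$ on $|z|=r$, and that it is $o(r^{-k})$ if the $\mathcal V_j'$ are bounded near $0$. Thus $C_k$ is meromorphic at $0$, with a pole of order less than $k$ in the second case.

The function $q_j$ is a root of $\prod_{i<k}(q-(Y_i-Y_k)^2)$, whose coefficients are meromorphic at $0$. It therefore has a Puiseux expansion there. As $q_j\not\equiv0$, its zeros on $\Sigma_j$ have no finite accumulation point. The statement about the support follows.

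Finally, let the $V_j$ be analytic at $0$. By (\ref{asym}), $zY_0=-(\kappa+o(1))x^\alpha$ at $z=-x$. Multiplying $E(Y_0,z)=0$ by $z^p$ gives
\[
z^pC_{p+1}=-z^{-1}(zY_0)^{p+1}+o(1),
\]
which is (\ref{kcurve}). \QED

\section{Comparison of two chains}\label{scomp}

We order configurations of the same sizes coordinatewise.

\begin{lemma}\label{fkg}
Consider two probability densities proportional to $\Xi\prod\omega_j(x_{jk})$ and $\Xi\prod\widetilde\omega_j(x_{jk})$, with the same sizes. Suppose $\omega_j$ is $\widetilde\omega_j$ times a nonnegative nonincreasing function, for every $j$. Then $\widetilde\E\Phi\le\E\Phi$ for every bounded nonincreasing $\Phi$.
\end{lemma}

\Proof The kernels $(y-x)_+^2$ and $1/(x+y)$ are totally positive of order two. So the second density satisfies $\widetilde\varrho(X\vee X')\widetilde\varrho(X\wedge X')\ge\widetilde\varrho(X)\widetilde\varrho(X')$. Under such a density nonincreasing functions are positively correlated, by the FKG inequality \cite{KR}. Apply this to $\Phi$ and the ratio of the two densities. \QED

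\begin{proposition}\label{comp}
Take two Lipschitz chains with the same $p$ and $a_j$, and with $\kappa>\widetilde\kappa$. Their potentials and sizes may differ. Let $h_j$ be nonincreasing with $0\le h_j(r)\le\theta/(1+r)$, and put $\Phi=\exp\sum_{j,k}h_j(N^{p+1}x_{jk})$. Then for $N\ge N_0$
\[
\widetilde\E\Phi\le e^{C\theta/N}\,\E\Phi+e^{C\theta N-cN^2},
\]
where $c,C,N_0$ depend only on the two chains.
\end{proposition}

\Proof Choose $\kappa>\kappa_1>\kappa_2>\widetilde\kappa$ and set
\[
y_j(\tau)=\Big(\frac{\pi\alpha\tau}{\kappa_1s_j}\Big)^{p+1}<\widetilde y_j(\tau)=\Big(\frac{\pi\alpha\tau}{\kappa_2s_j}\Big)^{p+1}.
\]
By (\ref{asym}) there is $\tau_0\in(0,1)$ such that
\[
\widetilde\mu_j[0,\widetilde y_j(\tau)]<\tau<\mu_j[0,y_j(\tau)],\qquad0<\tau\le\tau_0 .
\]
Fix a small $\delta<\tau_0/2$, and put $n=\lfloor\delta N\rfloor$, $n_0=\lfloor\tau_0N\rfloor$. Let $G$ be the event that $x_{jk}\le y_j(k/N)$ for all $j$ and all $n<k\le n_0$. Let $\widetilde G$ be the event that $\widetilde x_{jk}\ge\widetilde y_j(k/N)$ for the same indices. By Prop.~\ref{lln}, each fails with probability at most $e^{-cN^2}$.

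Condition on the points with $k>n$. The remaining points have a density as in Lemma~\ref{fkg}. Its weight $\omega_j$ is supported on $(0,x_{j,n+1})$, where almost everywhere
\begin{align*}
\mathcal F_j(x)&:=\frac{a_j}x-(\ln\omega_j)'(x)\\
&=NV_j'(x)+\sum_{k>n}\frac2{x_{jk}-x}+\sum_{i=j\pm1}\sum_{k>n}\frac1{x_{ik}+x}.
\end{align*}
Take any frozen points in $G$ and any in $\widetilde G$. Then $x_{j,n+1}<\widetilde x_{j,n+1}$. We compare $\mathcal F_j$ with $\widetilde{\mathcal F}_j$ for $x<x_{j,n+1}=O(\delta^{p+1})$, using constants independent of the small $\delta$.
\begin{itemize}
\item The potentials contribute $O(N)$, by the Lipschitz condition.
\item The terms with $k>n_0$ are positive in $\mathcal F_j$, and add up to $O(N)$ in $\widetilde{\mathcal F}_j$.
\item Each term of $\mathcal F_j$ with $n<k\le n_0$ exceeds its counterpart. On level $j$, for $n<k\le2n$, the excess is at least $2/y_j(k/N)-2/\widetilde y_j(k/N)\ge c\delta^{-p-1}$.
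\end{itemize}
Hence $\mathcal F_j-\widetilde{\mathcal F}_j\ge(c\delta^{-p}-C)N$, and we fix $\delta$ so that this is positive. Then $\omega_j/\widetilde\omega_j$ is nonincreasing.

Let $\Phi_n\le\Phi$ be the factor of $\Phi$ coming from $k\le n$. Lemma~\ref{fkg} gives
\[
\widetilde\E[\Phi_n\,|\,\widetilde G]\le\E[\Phi_n\,|\,G]\le\E\Phi+e^{-cN^2}\sup\Phi_n .
\]
On $\widetilde G$ the frozen points are bounded away from $0$, so $\Phi\le e^{C\theta N^{-p}}\Phi_n$ there. Everywhere, $\Phi\le e^{C\theta N}$. The assertion follows. \QED

\section{A solvable chain}\label{ssolv}

For $\sigma>0$ consider the chain with
\begin{equation}\label{solv}
t_j-t_{j+1}=d_j:=p+1-j,\qquad V_1(x)=\sigma x,\qquad V_2=\dots=V_p=0 .
\end{equation}
Assumption~\ref{ass} holds because $\beta_j=-1$ for $j\ge2$. Decreasing sizes with pure power weights are familiar from the $A_n$ Selberg integrals \cite{Wa}. The first level will turn out to be a Laguerre-type ensemble of the kind treated in \cite{FW}.

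We mark the quantities of this chain with a star. By Thm.~\ref{curve}, the function
\[
\prod_{j=0}^pz(Y_j+\sigma\alpha)=(-z)^{p+1}E(-\sigma\alpha,z)
\]
is entire, and equals $\kappa_*^{p+1}z+O(z^2)$ at $0$. At infinity its first factor is asymptotic to $\sigma z$ and the others tend to $d_j$. So it is linear, and
\[
\kappa_*^{p+1}=\sigma\,p!\,.
\]
Thus $\kappa_*$ can be any positive number. The law of the rescaled points $\xi_{jk}=(\kappa_*N)^{p+1}x_{jk}$ does not depend on $\sigma$.

\begin{proposition}\label{ratio}
For $\xi>0$ and $\eta\in\C$,
\begin{equation}\label{R}
\E_*\prod_k\frac{\xi_{1k}-\eta}{\xi_{1k}+\xi}\ \longrightarrow\ 1-(\xi+\eta)\int_0^1g_0(t\xi)f_1(t\eta)\,\d t .
\end{equation}
For $\xi=1$ the left side is bounded by $Ce^{C|\eta|}$, uniformly for large $N$.
\end{proposition}

\Proof {\em The first level.} Put $D_j=d_jN$, and suppose first that no $a_{k\ell}$ is an integer. Up to sign,
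\[
\frac{\Delta(X_j)\Delta(X_{j+1})}{\prod_{k,l}(x_{jk}+x_{j+1,l})}
\]
is the Cauchy--Vandermonde determinant. Its rows are indexed by $x\in X_j$, and its columns are $1/(x+y)$ for $y\in X_{j+1}$ and $x^m$ for $0\le m<D_j$. We may multiply each $1/(x+y)$ by $\big(\frac{1-x}{1+y}\big)^{D_j}$, since this adds to it a polynomial in $x$ of degree less than $D_j$. For non-integer $\gamma\in(-1,D_j)$, residue calculus gives
\[
\int_0^\infty\Big(\frac{1-x}{1+y}\Big)^{D_j}\frac{y^\gamma\,\d y}{x+y}=-\frac{\pi x^\gamma}{\sin\pi\gamma}+(\text{a polynomial of degree}<D_j).
\]
We can therefore integrate out levels $p,p-1,\dots,2$ by Andr\'eief's formula. The exponents met on level $j+1$ are $a_{j+1,s}+m$ with $s>j$ and $0\le m<D_s$. They lie in $(-1,D_j)$ for large $N$, because $d_s<d_j$. After dilation by $\sigma N$, the first level thus has density proportional to
\[
\Delta(X)\,\det[x_k^\gamma]_{\gamma\in\mathcal E}\,\prod_ke^{-x_k},\qquad
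\mathcal E=\{b_s+m:\ 1\le s\le p,\ 0\le m<D_s\}.
\]

{\em An exact formula.} Let $q_\gamma$ be the polynomials of degree less than $|\mathcal E|$ that are biorthogonal to the functions $t^\gamma e^{-t}/\Gamma(\gamma+1)$. The proof of Lemma~\ref{finite}(ii) gives
\[
\E_*\prod_k\frac{x_k-y}{x_k+x}=1-(x+y)e^x\sum_{\gamma\in\mathcal E}q_\gamma(y)h(\gamma),\qquad h(v)=\int_1^\infty e^{-xr}r^{-v-1}\d r .
\]
For a polynomial $q$, the function $\widehat q(v)=\int q(t)t^ve^{-t}\d t/\Gamma(v+1)$ is a polynomial of the same degree. One checks on monomials that
\[
q(y)=e^y\sum_{m\ge0}\widehat q(-m-1)\frac{(-y)^m}{m!}.
\]
For $q=\sum h(\gamma)q_\gamma$, the polynomial $\widehat q$ interpolates $h$ on $\mathcal E$. Let $\Pi(v)=\prod_{\gamma\in\mathcal E}(\gamma-v)$, and fix $-1<v_0<\min_{s\ge0}b_s$. Closing the contour to the right shows that
\[
\widehat q(u)=\int_{v_0+i\R}\frac{h(v)\,\Pi(u)}{(v-u)\,\Pi(v)}\,\frac{\d v}{2\pi i},\qquad u<v_0 .
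\]
Insert $h(v)=x^v\Gamma(-v)-\int_0^1e^{-xr}r^{-v-1}\d r$. For the second term close the contour to the left; it contributes $-\int_0^1e^{-xr}r^m\d r$ to $\widehat q(-m-1)$. Now sum over $m$, and put $x=\xi/\Lambda$, $y=\eta/\Lambda$ with $\Lambda=\prod D_s=(\kappa_*N)^{p+1}/(\sigma N)$. The left side of (\ref{R}) equals
\begin{equation}\label{exact}
e^{(\xi+\eta)/\Lambda}\bigg[1-(\xi+\eta)\sum_{m\ge0}\frac{(-\eta)^m}{m!}\int_{v_0+i\R}\frac{\Gamma(-v)\,\xi^v}{v+m+1}\,\Pi_m(v)\,\frac{\d v}{2\pi i}\bigg],
\end{equation}
where $\Pi_m(v)=\Lambda^{-m-1-v}\,\Pi(-m-1)/\Pi(v)$.

{\em The limit.} Since $\Pi(v)=\prod_{s\ge1}\Gamma(b_s+D_s-v)/\Gamma(b_s-v)$, we have
\[
\Pi_m(v)\to\prod_{s\ge1}\frac{\Gamma(b_s-v)}{\Gamma(b_s+m+1)}.
\]
On the contour $|\Pi(v)|\ge\Pi(v_0)$, and also $\Pi(-m-1)\le(C\Lambda)^m\Pi(-1)$. Hence $|\Pi_m(v)|\le C^{m+1}$. Formula (\ref{exact}) therefore extends to all admissible $a_j$ by continuity. The same estimate gives the stated bound and, by dominated convergence, the limit. \QED

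The other levels are controlled without further computation. Let
\[
\mathcal N_j=\sum_k\frac1{1+\xi_{jk}},\qquad\mathcal N=\sum_j\mathcal N_j .
\]

\begin{proposition}\label{moments}
For large $N$ and all $\theta\ge1$ we have $\E_*e^{\theta\mathcal N}\le\exp(e^{C\theta})$. Moreover
\[
\lim_{r\to0}\limsup_{N\to\infty}\P_*\big(\min_j\xi_{j1}\le r\big)=0 .
\]
\end{proposition}

\Proof By Bernoulli's inequality, $e^{\theta\mathcal N_1}\le\prod_k(\xi_{1k}+e^\theta)/(\xi_{1k}+1)$. So Prop.~\ref{ratio} gives the bound for $\mathcal N_1$.

Let $n_j(r)$ count the points of level $j$ in $(0,r]$. Suppose $m=n_{j+1}(r)$ exceeds a large constant, and condition on everything except the lowest $q=\lfloor m/8\rfloor$ points of level $j$. Their weight is $\xi^{a_j}(\xi+r)^{-m}$ times a nonincreasing function. We compare them with the $q$-point ensemble on $(0,\infty)$ whose weight is exactly $\xi^{a_j}(\xi+r)^{-m}$. Its partition function is proportional to $r^{q(q+a_j-m)}$. Differentiating in $r$ gives
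\[
\E\sum_k\frac{\xi_k}{\xi_k+r}=\frac{q(q+a_j)}m\le\frac q4 ,
\]
so on average at most $q/2$ of its points exceed $r$. By Lemma~\ref{fkg}, for all values of $m$,
\[
\E_*[n_j(r)\,|\,X_{j+1}]\ge\tfrac1{16}\,n_{j+1}(r)-C.
\]
Integrate against $\d r/(1+r)^2$ and apply Jensen's inequality. This gives $\E_*e^{\theta\mathcal N_{j+1}}\le e^{C\theta}\,\E_*e^{16\theta\mathcal N_j}$. Induction and H\"older's inequality prove the first claim.

For the second, condition on the points outside $(0,1]$. Except on an event whose probability tends to $0$ as $M\to\infty$, uniformly in $N$, at most $M$ points remain and the frozen ones satisfy $\sum1/\xi_{jk}\le M$. The conditional density is then proportional to $\Xi\prod\xi_{jk}^{a_j}$ times a factor that is at most $1$. This factor is at least $c(M)$ when all the remaining points lie in $(0,\frac12]$. By (\ref{local}), $\Xi\prod\xi_{jk}^{a_j}$ is integrable for each of the finitely many possible sizes. So the conditional probability of a point in $(0,r]$ tends to $0$ with $r$, uniformly. \QED

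\section{Universality at the origin}\label{suniv}

\begin{theorem}\label{main}
Let $p\ge1$. Consider the model (\ref{matrix}) under Assumption~\ref{ass}, with each $V_j$ Lipschitz near $0$ and $V_j(0)=0$. Let $\kappa$ be given by (\ref{kappa}).
\begin{enumerate}
\item[(a)] If $\kappa>0$ and $\lambda=(\kappa N)^{p+1}$, then for all $1\le j,\ell\le p$
\begin{equation}\label{limit}
\lim_{N\to\infty}\lambda^{b_{\ell-1}-b_j-1}\,\M_{j\ell}\Big(\frac\xi\lambda,\frac\eta\lambda\Big)=\xi^{-b_j}\eta^{b_{\ell-1}}\,\mathcal G_{j\ell}(\xi,\eta),
\end{equation}
uniformly for $\xi,\eta$ in compact subsets of $(0,\infty)$.
\item[(b)] If $\kappa=0$, then $N^{p+1}\min_jx_{j1}\to\infty$ in probability.
\end{enumerate}
\end{theorem}

\Proof For (b), fix $R>0$ and let $\Phi=\exp\#\{(j,k):N^{p+1}x_{jk}\le R\}$. By Prop.~\ref{comp}, $\limsup\E\Phi\le\limsup\E_*\Phi$ for every $\kappa_*>0$. By Prop.~\ref{moments} and the Cauchy--Schwarz inequality, the right side tends to $1$ as $\kappa_*\to0$. This proves (b).

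For (a) we pass to the variables $\xi_{jk}=\lambda x_{jk}$ and keep the same symbols. The weights become
\[
w_j(\xi)=\xi^{a_j}e^{-NV_j(\xi/\lambda)},
\]
and they tend to $\xi^{a_j}$ locally uniformly. The expression under the limit in (\ref{limit}) is the kernel (\ref{kernel}) of these weights. Let $\mathbb D=\C\setminus(-\infty,0]$.

{\em Step 1: comparison.} Let $0<\xi<-\eta$. Then $P_1(-\eta)/P_1(\xi)$ is an observable allowed in Prop.~\ref{comp}. Compare our chain with (\ref{solv}), once for $\kappa_*>\kappa$ and once for $\kappa_*<\kappa$, and let $\kappa_*\to\kappa$. Prop.~\ref{ratio} and Lemma~\ref{finite}(ii) give
\begin{equation}\label{M0}
\M_{01}(\xi,\eta)\to\int_0^1g_0(t\xi)f_1(t\eta)\,\d t,\qquad0<\xi<-\eta .
\end{equation}
Comparison with $\kappa_*=2\kappa$ and Prop.~\ref{moments} also give
\begin{equation}\label{expm}
\E e^{\theta\mathcal N}\le\exp(e^{C\theta}),\qquad\theta\ge1,
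\end{equation}
uniformly for large $N$. Here we used $C\theta N-cN^2\le C'\theta^2$.

{\em Step 2: bounds on the first column.} Let $\xi\in\mathbb D$ and $\eta$ be bounded. Let $d$ be the smaller of $1$ and the distance from $\xi$ to $(-\infty,0]$. We claim that
\begin{equation}\label{bound}
|\M_{j1}(\xi,\eta)|\le\exp(Cd^{-C}),\qquad0\le j\le p .
\end{equation}
Put $\theta=C(1+|\ln d|)$. Estimating factor by factor, for bounded $z$ and any configuration,
\begin{gather*}
|P_i(z)|\le P_i(1)e^{C\mathcal N},\qquad|P_i(\xi)|\ge P_i(1)e^{-\theta\mathcal N},\\
\int_1^2\ln|P_i(-r)|\,\d r\ge\ln P_i(1)-C\mathcal N .
\end{gather*}
The case $j=0$ follows from Lemma~\ref{finite}(ii), (\ref{expm}) and the maximum principle in $\eta$.

For $j\ge1$ use Lemma~\ref{finite}(i). The ratio in that integral is at most $e^{C\theta\mathcal N}J$ in modulus, where $J=P_1(1)P_j(1)/P_{j+1}(1)$. Add to $X'$ one point $r_i\in[1,2]$ on each level $i\le j$. This multiplies $\varrho(X')$ by
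\[
\prod_{i\le j}\frac{w_i(r_i)\,P_i(-r_i)^2}{P_{i-1}(r_i)P_{i+1}(r_i)}\ \prod_{i<j}\frac1{r_i+r_{i+1}} .
\]
By Jensen's inequality the integral of this factor over $[1,2]^j$ is at least $ce^{-C\mathcal N}J$, because $\prod_{i\le j}P_i^2/(P_{i-1}P_{i+1})=P_1P_j/P_{j+1}$. Adding points increases $\mathcal N$, and a full configuration arises in at most $(3\mathcal N)^j$ ways. Hence $|\M_{j1}|\le C\,\E e^{C\theta\mathcal N}$, and (\ref{expm}) gives (\ref{bound}).

{\em Step 3: the limit of the first column.} By (\ref{bound}) and Montel's theorem, every subsequence has a further subsequence along which each $\M_{j1}$ converges to some $m_j$, locally uniformly on $\mathbb D\times\C$. Fix $\eta$ and $0<r_1<r_2$. By (\ref{down}),
\[
\M_{j-1,1}(\xi,\eta)-\int_{r_1}^{r_2}\frac{w_j(r)\,\M_{j1}(r,\eta)}{r+\xi}\,\d r
\]
is holomorphic in the rectangle $-r_2<\Re\xi<-r_1$, $|\Im\xi|<1$. It is bounded there by $\exp(C|\Im\xi|^{-C})$.

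Levinson's theorem \cite[Ch.~VII]{Ko} says that a family of holomorphic functions in such a rectangle is locally bounded if it has a majorant $M(|\Im\xi|)$, with $M\ge e$ decreasing and $\int_0^1\ln\ln M<\infty$. So the limit is holomorphic in the rectangle. The Sokhotski--Plemelj formula then gives
\[
m_{j-1}(-r-i0,\eta)-m_{j-1}(-r+i0,\eta)=2\pi i\,r^{a_j}m_j(r,\eta),\qquad r>0 .
\]
Now (\ref{M0}) determines $m_0$ by analytic continuation. Induction with Lemma~\ref{meijer}(i) yields
\[
m_j(\xi,\eta)=\xi^{-b_j}\int_0^1g_j(t\xi)f_1(t\eta)\,\d t .
\]
This does not depend on the subsequence. By Lemma~\ref{meijer}(ii), (\ref{limit}) holds for $\ell=1$, locally uniformly on $\mathbb D^2$.

{\em Step 4: the last row.} Reversing the chain preserves $\kappa$, and turns $\M_{p\ell}(\xi,\eta)$ into $\M_{p+1-\ell,1}(\eta,\xi)$. It replaces $b_s$ by $b_p-b_{p-s}$. It therefore replaces $f_1(\xi)$ by $\xi^{-b_p}g_p(\xi)$, and $g_{p+1-\ell}(\eta)$ by $\eta^{b_p}f_\ell(\eta)$. So Step 3 for the reversed chain and Lemma~\ref{meijer}(ii) give (\ref{limit}) for $j=p$.

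{\em Step 5: all the kernels.} Put $H_{j\ell}=(\epsilon_j\xi-\epsilon_\ell\eta)\M_{j\ell}$. By Lemma~\ref{meijer}(iii) there are positive $\xi_0,\dots,\xi_p$ and $\eta_0,\dots,\eta_p$ with $\det[B_{p1}(\xi_i,\eta_k)]\ne0$. By Step 3, the matrix $[H_{p1}(\xi_i,\eta_k)]$ is invertible for large $N$. Since $H$ has rank at most $p+1$ by Lemma~\ref{finite}(iii),
\[
H_{j\ell}(\xi,\eta)=\big[H_{j1}(\xi,\eta_k)\big]_k\ \big[H_{p1}(\xi_i,\eta_k)\big]^{-1}\ \big[H_{p\ell}(\xi_i,\eta)\big]_i .
\]
The kernel $\xi^{-b_j}\eta^{b_{\ell-1}}B_{j\ell}$ satisfies the same identity, by Lemma~\ref{meijer}(iii). Steps 3 and 4 therefore show that it is the limit of $H_{j\ell}$, locally uniformly on $\mathbb D^2$. Finally $\M_{j\ell}$ is holomorphic for $\Re\xi,\Re\eta>0$, so the maximum principle in $\eta$ allows us to divide by $\epsilon_j\xi-\epsilon_\ell\eta$. \QED

\begin{remark}\rm
Written for $\mathbb K_{j\ell}$, (\ref{limit}) is exactly the limit in \cite[Conj.~2.10]{BB}, with
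\[
c_0=\kappa^{-p-1},\qquad\varpi_j=(p+1)\big(b_j-\tfrac12a_j\big).
\]
By Thm.~\ref{origin} it holds for the Laguerre chain of any length, and for all nondecreasing potentials in our class. The conjecture is stated without the condition $\kappa>0$. Part (b) and Example~\ref{ex} show that this condition cannot be omitted.
\end{remark}

\appendix
\section{Proof of Proposition~\ref{lln}}\label{app}

The scheme is the usual one, and existence and uniqueness are also covered by \cite{HK}. The attraction between levels at the origin is what needs care.

{\em The functional.} Let $Q(u)=\frac12\sum_{j=0}^p(u_j-u_{j+1})^2$, with $u_0=u_{p+1}=0$. Put $\mathbf t=(t_j)$, $\widehat\mu_j(s)=\int e^{-sx}\d\mu_j$ and $\widetilde V_j=V_j-\beta_j\ln(1+x)$. Note that $\widetilde V_j\ge c\ln(1+x)-C$. Frullani's formula $\ln x=\int_0^\infty(e^{-s}-e^{-sx})\,\d s/s$ gives
\begin{multline}\label{laplace}
S[\mu]=\sum_j\iint\ln\frac{x+y}{|x-y|}\,\d\mu_j\d\mu_j+\int_0^\infty Q\big(\widehat\mu(s)-e^{-s}\mathbf t\big)\frac{\d s}s\\
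+\sum_j\int\widetilde V_j\,\d\mu_j+Q(\mathbf t)\ln2 .
\end{multline}
We give the first kernel the value $0$ at $(0,0)$. The two sides are finite together, since finiteness of the second term forces $\iint\ln^+\frac1{x+y}\,\d\mu_i\d\mu_j<\infty$. Each term is bounded below and weakly lower semicontinuous, and the sublevel sets are tight. So a minimizer exists. It has finite energy and hence no atoms.

Varying one component shows that (\ref{EL}) is $\ge0$ quasi-everywhere and vanishes $\mu_j$-a.e. It is lower semicontinuous on $(0,\infty)$, so it is $\le0$ on $\supp\mu_j\setminus\{0\}$. It tends to $+\infty$ with $x$, so the support is compact. The quadratic part of $S$ is half the sum of the logarithmic energies of $\nu_j-\nu_{j+1}$, $0\le j\le p$. Uniqueness follows, because a nonzero signed measure of mass zero has positive energy \cite[Lemma~I.1.8]{ST}.

{\em An inequality on the lattice.} Choose $\varepsilon>0$ so small that $a_j'=a_j-\varepsilon$ still satisfy $a'_{k\ell}>-1$. A vector $n\in\mathbb Z_{\ge0}^p$ is the sum of the indicators of the maximal intervals in the sets $\{j:n_j\ge i\}$, $i\ge1$. The number of these intervals is $\frac12\sum|n_j-n_{j+1}|\le Q(n)$. Hence $Q(n)+a'\cdot n\ge0$. The negative part of $Q(u)+a'\cdot u$ is Lipschitz on $\R^p$, since it has compact support. Thus
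\begin{equation}\label{lattice}
Q(u)+a'\cdot u\ge-C|u-n|,\qquad u\in\R^p,\ n\in\mathbb Z^p_{\ge0}.
\end{equation}
Apply this with $u(s)=N(\widehat\mu^N(s)-e^{-s}\mathbf t)$ and $n_j(s)=\#\{k:x_{jk}\le1/s\}$. For every configuration, $\int_1^\infty|u-n|\,\d s/s\le CN$. So for $M\ge1$,
\begin{equation}\label{tail}
\exp\Big(-\int_M^\infty Q(u(s))\frac{\d s}s\Big)\le e^{C_MN}\prod_{j,k}\min(x_{jk},1)^{-a_j'} .
\end{equation}

{\em The upper bound.} We have exactly
\[
\varrho(X)=e^{-N^2S^{\ne}[\mu^N]}\prod_{j,k}\tfrac12x_{jk}^{a_j-1},
\]
where $S^{\ne}$ is (\ref{laplace}) with the diagonal omitted from its first term. Taking $N=1$, $V_j=0$ and arbitrary sizes $t_j\ge0$, we get from (\ref{tail})
\begin{equation}\label{local}
\Xi(X)\prod x_{jk}^{a_j}\le C\prod x_{jk}^{\varepsilon-1}\qquad\text{if all }x_{jk}\le1,
\end{equation}
with $C$ depending on the sizes.

In general, let $S_M$ be (\ref{laplace}) with the first kernel truncated at height $M$ and the $s$-integral restricted to $(0,M)$. We use (\ref{tail}) near $0$, and a fixed multiple of $\widetilde V_j$ to gain decay at infinity. This gives
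\[
\varrho(X)\le\exp\big(-N(N-C)S_M[\mu^N]+C_MN\big)\prod_{j,k}\min\big(x_{jk}^{\varepsilon-1},x_{jk}^{-2}\big).
\]
The functionals $S_M$ increase to $S$ and have compact sublevel sets. Therefore, for every weakly closed set $\mathcal C$,
\[
\limsup N^{-2}\ln\int_{\mu^N\in\mathcal C}\varrho\le-\inf_{\mathcal C}S .
\]

{\em The lower bound.} If $\mu'$ has bounded densities with compact support in $(0,\infty)$, Jensen's inequality gives $\ln\mathcal Z\ge-N^2S[\mu']-O(N\ln N)$. Such measures approach the minimum of $S$. To see this, restrict $\mu_j$ to $[\delta,\infty)$, renormalize, and convolve with a narrow uniform density. The first two operations change $S$ little, by dominated convergence. The third does not increase the self-energies, and changes the other terms little by continuity.

It follows that $\mu^N$ leaves any given weak neighbourhood of $\mu$ with probability at most $e^{-cN^2}$. Since $\mu$ has no atoms, weak convergence to $\mu$ implies uniform convergence of the distribution functions. \QED

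\end{document}
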